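\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{The Classification of Eggs in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{egg, finite field, power sum, translation generalized quadrangle}
\subjclass[2020]{51E12, 51E20, 11T06, 14G15}

\begin{abstract}
An egg of $\mathrm{PG}(4n-1,p)$ is a generalized ovoid whose elements are $(n-1)$-spaces. For odd $p$, eggs have been classified when $n=1$, and otherwise only under additional hypotheses. We prove that if the prime $p$ is sufficiently large in terms of $n$, then every egg is elementary or of Kantor--Knuth type. This determines the translation generalized quadrangles of order $(p^n,p^{2n})$ for such $p$.
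\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, $q=p^n$ and $V=\F_p^{4n}$. An {\em egg} in $V$ is a set $\cO$ of $q^2+1$ subspaces of dimension $n$, any three of them independent, such that each $X\in\cO$ lies in a $3n$-dimensional subspace, its {\em tangent space}, which meets the other elements trivially. Eggs go back to Thas \cite{Th71}, and they are equivalent to translation generalized quadrangles of order $(q,q^2)$ \cite[\S8.7]{PT}. Given $\sigma\in\operatorname{Aut}\F_q$ and a nonsquare $\nu\in\F_q$, the subspaces $X_\infty=\{(0,0,0,w):w\in\F_q\}$ and
\[
X_{a,b}=\{(t,\ at,\ bt^\sigma,\ a^2t-\nu b^2t^\sigma):t\in\F_q\},\qquad a,b\in\F_q,
\]
form an egg $\cO_{\sigma,\nu}$ in $\F_q^4$. It is {\em elementary} (an elliptic quadric) if $\sigma=1$, and of {\em Kantor--Knuth type} otherwise \cite{Kan,Pay}. The other known eggs of odd order have $p=3$; see \cite{LP}.

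The classification of eggs is a long-standing problem. The case $n=1$ is the theorem of Barlotti and Panella \cite{Bar,Pan}. Thas \cite{Th94,Th97} related the so-called good eggs to semifield flocks and to Veronese surfaces, and it follows from work of Ball, Blokhuis and Lavrauw \cite{BBL} that a good egg is one of the $\cO_{\sigma,\nu}$ if $p\ge 4n^2-8n+2$. We show that for large $p$ no hypothesis on the egg is needed.

\begin{thm}\label{T1.1}
For every $n\ge1$ there is a constant $p_0(n)$ such that, for all primes $p>p_0(n)$, the eggs in $\F_p^{4n}$ are precisely the images of the $\cO_{\sigma,\nu}$ under $\F_p$-linear isomorphisms.
\end{thm}

The first difficulty is that an egg is not given by equations. We obtain equations from vanishing power sums, by the next theorem. For $\varphi:\F_p^N\to\Z$, put $\widehat\varphi(\xi)=\sum_v\varphi(v)\zeta^{\xi\cdot v}$, where $\zeta=e^{2\pi i/p}$. For an irreducible affine variety $Z$, let $\rho(Z)$ be the largest rank, on the tangent space at a smooth point of $Z$, of the Hessian of a polynomial vanishing on $Z$.

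\begin{thm}\label{T1.2}
For every $N$ there is an $\epsilon>0$ with the following property. Let $p>1/\epsilon$ and $m\in\Z_{\ge0}$. Assume that the nonzero values of $\varphi:\F_p^N\to\Z$ are prime to $p$ and that all values of $\widehat\varphi$ lie in $p^m\Z[\zeta]$. Let $g_0$ be a polynomial over $\F_p$ of degree $\le\epsilon p$ such that $S=\{v:\varphi(v)\ne0,\ g_0(v)\ne0\}$ is nonempty. Then there is an absolutely irreducible variety $Z\subset\mathbb A^N$ over $\F_p$ with
\[
\deg Z\le1/\epsilon,\qquad |S\cap Z|\ge\epsilon p^{\dim Z},\qquad \dim Z-\tfrac12\rho(Z)\ge m.
\]
\end{thm}

Section 2 contains the proof of Theorem~\ref{T1.2}, and Section 3 that of Theorem~\ref{T1.1}. Section 4 turns to generalized quadrangles.

\medskip

\noindent{\bf Remark.} The examples with $p=3$ show that some restriction on $p$ is necessary. Our proof uses a compactness argument and gives no explicit value of $p_0(n)$.

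\section{Proof of Theorem~\ref{T1.2}}

The proof combines several known devices: Stickelberger's theorem as used by Ax \cite{Ax}, the Cartier operator in the form used by Fedder \cite{Fed}, interpolation at isolated zeros \cite{SS,CP}, the closure bound of Nie and Wang \cite{NW}, and the determinant of St\"ohr and Voloch \cite{SV}.

Put $S_g=\{v:\varphi(v)\ne0,\ g(v)\ne0\}$. For an integer polynomial $P$, let $\delta P=(P^p-P(x_1^p,x_2^p,\dots))/p$. With $w(P_1,\dots,P_r)=((\sum P_i)^p-\sum P_i^p)/p$, we have
\begin{equation}\label{2.1}
\delta\Bigl(\sum P_i\Bigr)=\sum\delta P_i+w(P_1,\dots,P_r),\qquad \delta(PQ)\equiv P^p\delta Q+Q^p\delta P\pmod p.
\end{equation}
Polynomials over $\F_p$ are lifted to $\Z$ without changing their degrees.

\begin{lem}\label{L2.1}
Let $g,F$ have degree $\le d$, and let $F$ vanish on $S_g$. If $0\le i\le N$ and $\deg H+3Nd<(m-i)(p-1)$, then $\sum_{v\in S_g}(\varphi\, g^{N+1}(\delta F)^iH)(v)=0$ in $\F_p$.
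\end{lem}

\begin{proof}
Let $[\,\cdot\,]$ be the Teichm\"uller lift, and give $p$ valuation $1$. For $0\le a\le p-1$, the function $[x]^a$ is a combination of additive characters with coefficients of valuation $\ge-a/(p-1)$. This is Stickelberger's theorem for $0<a<p-1$, and is clear otherwise. Hence $\sum_v\varphi(v)P([v])$ has valuation $\ge m-\deg P/(p-1)$ for all $P\in\Z[x]$. For $P=g^{N+1}F^iH$, the sum is therefore $0$ modulo $p^{i+1}$, and so is each term with $v\notin S_g$. For $v\in S_g$ we have $F([v])\equiv-p\,\delta F([v])\pmod{p^2}$. Now divide by $p^i$.
\end{proof}

\begin{lem}\label{L2.2}
Let $g,F_1,\dots,F_c$ have degree $\le d$, where $d\ge1$ and $14Nd<p-1$. Assume that the $F_j$ vanish on $S_g$ and have independent differentials at $s_0\in S_g$. Let $F$ be an $\F_p$-linear combination of the $F_j$ whose Hessian at $s_0$ has rank $\rho$ on $\bigcap\ker dF_j(s_0)$. Then $k-\rho/2\ge m$, where $k=N-c$.
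\end{lem}

\begin{proof}
After an affine change of variables, $s_0=0$, the linear part of $F_j$ is $x_{k+j}$, and the quadratic part of $F$ is $\sum_{i\le\rho}e_ix_i^2$ modulo $x_{k+1},\dots,x_N$, with $e_i\ne0$. Take new variables $y$, and put $z=x-y$,
\[
\Lambda=\sum_i\partial_iF(x)\,z_i,\qquad R=F(y)-F(x)+\Lambda,\qquad H=\delta F(y)-\delta F(x)+\delta\Lambda.
\]
Modulo $(F(x),F(y))$ we have $\Lambda\equiv R$ and $H\equiv\delta R$. By Taylor's formula, $R=\sum_{i\le j} r_{ij}(x,y)z_iz_j$, so \eqref{2.1} gives $\delta R\equiv w((r_{ij}z_iz_j)_{i\le j})$ modulo $(p,z_1^p,\dots,z_N^p)$. Write $\rho(p-1)/2=ap+b$ with $0\le b<p$, and let
\[
G(x,y)=\prod_{i=1}^N(1-x_i^{p-1})\cdot\prod_{j=1}^cF_j(x)^{p-1}\cdot H^a\Lambda^b\prod_{\rho<i\le k}z_i^{p-1}.
\]
For $s\in\F_p^N$, let $\gamma(s)\in\F_p$ be the coefficient of $\prod_i(x_i-s_i)^{p-1}$ in the expansion of $G(x,s)$ at $s$.

Let $s\in S_g$ and compute modulo the $z_i^p$. The product $\prod F_j^{p-1}$ annihilates $F$, so $H$ and $\Lambda$ may be replaced by $\delta R$ and $R$, which have orders $\ge2p$ and $\ge2$. The factors of $G$ after the first product then have total order $\ge N(p-1)$. Thus $\gamma(s)=0$ if $s\ne0$. At $s=0$, the multinomial theorem gives
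\[
\gamma(0)=\frac{(ap+b)!}{p^a\,(\frac{p-1}2)!^{\,\rho}}\prod_ie_i^{(p-1)/2}\ne0.
\]
Hence $\sum_{S_g}\varphi g^{N+1}\gamma\ne0$.

On the other hand, for $s\in\F_p$, the coefficient of $(x-s)^{p-1}$ in $x^j$ is $s^h$ if $j=ph+p-1$, and is $0$ if $j$ is not of this form. Since $\deg_xG\le4Npd$ and $\deg_y\delta\Lambda\le p$, it follows that
\[
\gamma=\sum_{i\le a}(\delta F)^iH_i,\qquad \deg H_i\le(k-\rho/2)(p-1)-ip+4Nd.
\]
If $k-\rho/2\le m-\frac12$, Lemma~\ref{L2.1} applies to every term, a contradiction.
\end{proof}

We also need two interpolation facts.
\begin{itemize}
\item[(A)] If $A\subset\F_p^r$ and $1\le u\le p$, some box $B_1\times\dots\times B_r$ with $|B_i|=u$ contains at least $(u/p)^r|A|$ points of $A$. This follows by averaging.
\item[(B)] If $f_1,\dots,f_N\in\overline\F_p[x_1,\dots,x_N]$ have degree $\le e$, the polynomials of degree $\le Ne$ map onto the product of the local algebras of $\overline\F_p[x]/(f)$ at the isolated zeros. Indeed, write $f_i(x)-f_i(y)=\sum a_{ij}(x_j-y_j)$. By \cite[\S3]{SS}, every element of that product is obtained from $\det(a_{ij})$ by applying a linear functional in $y$.
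\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
$1^\circ$ Choose $\eta_{N+1}=1$, and then $\eta_N,\dots,\eta_0,\epsilon$, each sufficiently small in terms of the previous one. Call $(g,F_1,\dots,F_c)$ a {\em chart} if all degrees are $\le\eta_cp$, the set $S_g$ is nonempty, the $F_j$ vanish on $S_g$, and $g$ is divisible by $g_0$ and by a $c\times c$ minor $\Delta$ of the Jacobian matrix of the $F_j$. There is a chart with $c=0$; take one with $c$ maximal. Put
\[
k=N-c,\quad d=\eta_cp,\quad D=\eta_{c+1}p,\quad u=\lfloor D/(10N^2)\rfloor,\quad \alpha=u/p.
\]
Fix an integer $e>8\alpha^{-N}$ bounded in terms of $\eta_{c+1}$. We may assume that $\eta_c$ is small in terms of $e$.

The variety $Y=\{F_1=\dots=F_c=0,\ \Delta\ne0\}$ is smooth, with local coordinates $x_1,\dots,x_k$, say. On $Y$, the function $\Delta\,\partial P/\partial x_i$ is a minor $D_iP$ of the Jacobian matrix of $(P,F_1,\dots,F_c)$, of degree $\le\deg P+Nd$.

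Let $\deg h\le u$ and $S'=S_{gh}\ne\emptyset$. If $P$ vanishes on $S'$ and $\deg P\le D/4$, then so does $D_iP$; otherwise $(ghD_iP,F_1,\dots,F_c,P)$ would be a chart. Iterating, we obtain
\begin{equation}\label{2.2}
P|_{S'}=0,\ \deg P\le N^2u\quad\Longrightarrow\quad P|_Y\text{ has order $\ge e$ at each point of }S'.
\end{equation}

$2^\circ$ Let $I$ be the space of polynomials over $\overline\F_p$ of degree $\le Nu$ vanishing on $S'$. Call $s\in S'$ {\em good} if $I$ vanishes on the component of $Y$ through $s$. We claim that at least half of the points of $S'$ are good.

Otherwise, by (A), some box contains $\alpha^N|S'|/2$ bad points. Choose $P\in I$ which is nonzero on the component through each of them. Let $L_1,\dots,L_{k-1}$ be general linear combinations of the polynomials $\beta_i=\prod_{a\in B_i}(x_i-a)$. The bad points in the box are isolated zeros of $F_1,\dots,F_c,P,L_1,\dots,L_{k-1}$. By \eqref{2.2}, the local algebra at such a point has the quotient $\cO_{Y,s}/(\mathfrak m_s^e,L_1,\dots,L_{k-1})$, of length $\ge e$. By (B), the polynomials of degree $\le N^2u$ map onto the product of these quotients, and by \eqref{2.2} those vanishing on $S'$ map to $0$. Thus $e\alpha^N|S'|/2\le|S'|$, which is false.

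$3^\circ$ In this step and the next, assume $k\ge1$. Let $j>k$ and $a\in\F_p^k$ with $a_1\ne0$, and put $\partial=\sum a_i\partial/\partial x_i$. Let $\mu$ be the vector of the $M=\binom{e+2}2$ monomials of degree $\le e$ in $x_1,x_j$. After multiplication by a power of $\Delta$, the Wronskian $\det(\mu,\partial\mu,\dots,\partial^{M-1}\mu)$ is a polynomial $W_{a,j}$ of degree $\le u$. We claim that it vanishes on $S_g$.

If not, take $h=W_{a,j}$ above. Change $x_2,\dots,x_k$ linearly so that $\partial$ annihilates them. Let $\mu^{(p)}$ consist of the $p$th powers of the entries of $\mu$. After multiplication by a power of $\Delta$, the determinant $\det(\mu^{(p)},\mu,\dots,\partial^{M-2}\mu)$ has degree $\le2ep$. By Taylor's formula it has order exactly $M-1$ at each $s\in S'$, along the curve in $Y$ on which $x_2,\dots,x_k$ are constant.

Choose $B_2,\dots,B_k$ so that $\alpha^{k-1}|S'|/2$ good points satisfy $\beta_2=\dots=\beta_k=0$. Let $\Gamma$ be the union of the irreducible curves just described through these points. By B\'ezout's theorem,
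\[
(M-1)\alpha^{k-1}|S'|/2\le2ep\deg\Gamma.
\]
The union of $u$ general hyperplanes cuts $\Gamma$ in $u\deg\Gamma$ points. These are isolated zeros of $N$ polynomials of degree $\le u$, and $I$ vanishes on them. So (B) gives $u\deg\Gamma\le|S'|$. Hence $(M-1)\alpha^k\le4e$, contrary to the choice of $e$.

$4^\circ$ From now on $S'=S_g$. Let $Z$ be the closure of the component through a good point. Since that point is rational and smooth, $Z$ is defined over $\F_p$. We show that $\deg Z\le e^N$.

The $W_{a,j}$ vanish on $Z$. They have bounded degree in $a$, so this holds for all $a\in\overline\F_p^k$. Consider a branch $x_j(\tau)$, $j>k$, of $Z$ above a general line $x^0+\tau a$ in $\mathbb A^k$. Series with distinct orders $<p$ have nonzero Wronskian. Hence $P_j(\tau,x_j(\tau))\equiv0\pmod{\tau^p}$ for some $P_j\ne0$ of degree $\le e$. Some root $y_j$ of $P_j(\tau,\cdot)$ then agrees with $x_j(\tau)$ to order $p/e-1$. The point $(x^0+\tau a,y)$ lies on a curve of degree $\le e^N$, and each $F_l$ vanishes there to order $\ge p/e-1>de^N$, hence identically. By Hensel's lemma, $y_j=x_j(\tau)$.

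Let $H_j$ be the irreducible equation satisfied by $x_1,\dots,x_k,x_j$ on $Z$. By Bertini's irreducibility theorem, $H_j(x^0+\tau a,x_j)$ is irreducible. It has degree $\deg H_j$ and divides $P_j$. Thus $\deg H_j\le e$, and $\deg Z\le e^N$.

$5^\circ$ By the Lang--Weil estimate, each such $Z$ has at least $p^k/2$ rational points in $Y$, and these sets are disjoint for different $Z$. They consist of zeros of $I$. By (A) and (B), $I$ has at most $\alpha^{-N}|S'|$ rational zeros. So one $Z$ contains at least $\alpha^Np^k/4$ points of $S'\subset S$.

Finally, let $\rho$ be the largest rank on $T_sY$ of the Hessian of $\sum\lambda_jF_j$, for $s\in S'$ and $\lambda\in\F_p^c$. Write this form in the basis $D_1,\dots,D_k$, and expand its minors of order $\rho+1$ in $\lambda$. The coefficients belong to $I$, so they vanish on $Z$. Thus $\rho(Z)\le\rho$, and Lemma~\ref{L2.2} completes the proof.
\end{proof}

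\section{Proof of Theorem~\ref{T1.1}}

Let $\cO$ be an egg and $C\subset V$ the union of its elements. By \cite[8.7.2]{PT}, the annihilators of the tangent spaces form an egg $\cO^*$ in $V^*$, with tangent spaces $X^\perp$, and each vector outside $C$ lies in exactly $q+1$ tangent spaces. Let $C^*$ be the union of the elements of $\cO^*$. Since $\widehat{1_C}(\xi)=q\,|\{X\in\cO:X\subset\ker\xi\}|-q^2$, we have
\begin{equation}\label{3.1}
\widehat{1_C}=q-q^21_{C^*}+q^31_{\{0\}}.
\end{equation}

\begin{lem}\label{L3.1}
{\rm(i)} An affine subspace in which $C$ has density $>4/p$ lies in an element of $\cO$.

{\rm(ii)} If $\gamma=O(1)$, there are $O(\beta^{1/2}\gamma^{2/3}q^4)$ incidences between any $\beta q^2$ tangent spaces and any $\gamma q^3$ vectors.
\end{lem}

\begin{proof}
(i) A linear subspace $L$ which lies in no element contains some $v\notin C$. Every projective line through $v$ meets $C$ in at most two points, so $|C\cap L|\le2|L|/p$. Apply this to the linear span.

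(ii) Let $\beta q+y(v)$ be the number of the given spaces containing $v$. Their indicator functions have mean $1/q$, and any three are independent, because $\cO^*$ is an egg. So $\sum y^2\le\beta q^5$ and $\sum y^3\le\beta q^5$. As $y\ge-\beta q$, we get $\sum|y|^3\le\beta q^5+2\beta^2q^6\ll\beta^{3/2}q^6$. Now use H\"older's inequality.
\end{proof}

Fix $n$, an egg for each $p$ in an infinite set of primes, and a nonprincipal ultrafilter on that set. All estimates are understood along the ultrafilter. Let $\F$ and $\E$ be the ultraproducts of the fields $\F_p$ and $\F_q$. They have characteristic $0$, and $\E/\F$ is cyclic of degree $n$. A variety over $\F$ amounts to a sequence of varieties over $\F_p$ of bounded complexity, whose points we count by the Lang--Weil estimate. {\em Definable} means definable in the language of rings, with parameters. By \cite{CDM}, the nonempty sets in a definable family have sizes $(\mu+o(1))p^e$ for finitely many pairs $(\mu,e)$, and each pair occurs on a definable set of parameters.

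\begin{lem}\label{L3.2}
{\rm(i)} $C$ is contained in finitely many absolutely irreducible cones $Z$ over $\F$, each with $\dim Z=3n$, $\rho(Z)=2n$ and $|C\cap Z|\gg q^3$. Each $Z$ is swept out by a $2n$-dimensional family $U$ of $n$-dimensional subspaces $X_u$, with a constant tangent space $T_u$ along $X_u$. All but $o(q^2)$ elements of $\cO$ belong to these families.

{\rm(ii)} If $\cO'$ is another egg, whose union $C'$ differs from $C$ in $o(q^3)$ vectors, then $\cO'=\cO$.
\end{lem}

\begin{proof}
By \eqref{3.1}, Theorem~\ref{T1.2} applies with $m=2n$ to $\varphi=1_C-q1_{\{0\}}$ and to $\varphi=1_C-1_{C'}$. Let $Z$ be a resulting variety and $k=\dim Z$; then $k\le3n$ since $|S|\ll q^3$. By biduality \cite{Kle}, a general tangent hyperplane touches $Z$ along an affine subspace of dimension $k-\rho(Z)\ge4n-k$. Consider the rational pairs consisting of a point and a tangent hyperplane at it. A positive proportion have their point in $S$. For almost all of those, $S$ has density $>p^{-1/2}$ in the contact subspace. By Lemma~\ref{L3.1}(i), that subspace lies in an element of $\cO$ or $\cO'$. Hence $k=3n$, $\rho(Z)=2n$, and the contact subspace equals the element.

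In case (ii) this contradicts $|S|=o(q^3)$, so $C=C'$, and $\cO=\cO'$ by Lemma~\ref{L3.1}(i). In case (i), Zariski density shows that the contact subspace at a general point is linear and independent of the hyperplane. This gives $U$. As long as $C$ is not covered, apply Theorem~\ref{T1.2} again, with $g_0$ vanishing on the varieties found so far but not on $C$. Each new variety accounts for $(\epsilon-o(1))q^3$ new vectors, so the process stops.
\end{proof}

The dual cone $Z^\vee$ is swept out by the $T_u^\perp$. It has dimension $3n$, and its tangent space along $T_u^\perp$ is $X_u^\perp$.

\begin{lem}\label{L3.3}
$C$ differs from a definable cone in $o(q^3)$ vectors.
\end{lem}

\begin{proof}
Fix one of the cones $Z$. Call the tangent spaces of $\cO$ {\em true}. If $v\ne0$ lies in $\tau(v)$ true spaces, then $1_C(v)=1-(\tau(v)-1)/q$. It suffices to approximate $\tau/q$ in mean on $Z(\F)$ by a {\em step function}, that is, a finite linear combination of indicators of definable sets. (The resulting set can be made a cone by \cite{CDM}.)

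$1^\circ$ By Lemma~\ref{L3.2} for $\cO^*$, almost all true spaces lie in finitely many $2n$-dimensional families $U^*$. The others are negligible by Lemma~\ref{L3.1}(ii). Partition the rational incident pairs in $Z\times U^*$ among finitely many absolutely irreducible varieties $R$, each smooth over its two images. We need only consider an $R$ containing $\gg q^4$ true incidences. By Lemma~\ref{L3.1}(ii) these involve $\gg q^2$ true spaces and $\gg q^3$ vectors, so both projections are dominant. Each of these true spaces has $\gg p^{\dim R-2n}$ incidences in $R$, whence $\dim R=4n$.

Let $Z',U'$ be the normalizations of $Z,U^*$ in the function field of $R$. After shrinking, $R\to Z'$ and $R\to U'$ are smooth with absolutely irreducible fibers of dimensions $n$ and $2n$. The walks $T_0,v_1,T_1,\dots,v_j,T_j$ along $R$ then form an absolutely irreducible variety.

$2^\circ$ Let $b_j$ and $c_j$ be the codimensions of the loci of $(T_0,T_j)$ in $U'\times U'$ and of $(T_0,v_j)$ in $U'\times Z'$. The locus of $(T_0,T_j,v_{j+1})$ has dimension $6n-b_j$, and this is at most $6n-c_{j+1}$. So $c_{j+1}\le b_j$. The locus of $(T_0,v_j,T_j)$ has dimension $6n-c_j$, and a positive proportion of rational walks end in a true space. Fixing a suitable $T_0$, we find $\gg p^{-c_j}q^4$ incidences between $O(p^{-b_j}q^2)$ true spaces and $O(p^{-c_j}q^3)$ vectors. Lemma~\ref{L3.1}(ii) gives $b_j\le\frac23c_j$. Therefore $b_j=0$ for some $j$.

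$3^\circ$ Let $\cR$ send a function on $U'(\F)$ to its averages over the fibers of $R\to Z'$. We use normalized counting measures. Since $b_j=0$, the kernel of $(\cR^*\cR)^j$ is approximated in mean by a step function. Tao's algebraic regularity lemma \cite[Lemma 5]{Tao} says that the vertex sets of a definable bipartite graph have finite definable partitions such that, on each pair of cells, the graph differs from a constant by $O(p^{-1/4})$ in cut norm. Hence there is a finite definable partition of $U'(\F)$ such that $\langle(\cR^*\cR)^jf,f\rangle=o(1)$ for all bounded $f$ with mean $0$ on each cell. By the spectral theorem, $\|\cR f\|_2=o(1)$ for such $f$. Thus, when applying $\cR$ to the indicator of the true spaces, we may replace it by its averages on the cells. By \cite{CDM} the result is approximated by a step function. Summing over the fibers of $Z'\to Z$ and over $R$ finishes the proof.
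\end{proof}

\begin{lem}\label{L3.4}
There is only one cone $Z$ in Lemma~\ref{L3.2}. For all but $o(q^2)$ points $u\in U(\F)$, the space $X_u$ belongs to $\cO$ and $T_u$ is its tangent space.
\end{lem}

\begin{proof}
We use the following facts on geometrically simple perverse sheaves $K$ on $\PP(V)$, pure of weight $0$ and of bounded complexity.
\begin{itemize}
\item[(a)] The trace functions $t_K$ have $\ell^2$-norm $1+o(1)$. Those of geometrically nonisomorphic sheaves have inner product $o(1)$. Bounded complexity is preserved by the six operations, middle extension and passage to constituents \cite[\S\S6--7]{QST}.
\item[(b)] If $K$ is not geometrically constant, its Radon transform has exactly one nonconstant constituent $K^\vee$, and $K^\vee$ determines $K$ \cite{Bry}, \cite[Ch.\ IV]{KW}. Thus $p^{1-2n}\sum_{x\in H}t_K(x)=t_{K^\vee}(H)+\text{const}$.
\item[(c)] Outside the zero sections, the singular supports of $K$ and of its Radon transform correspond under the Legendre transform \cite[\S3]{Bei}, \cite{Brr}. In particular, the support of $K^\vee$ contains the dual variety of the support of $K$.
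\end{itemize}

Let $Z_1,Z_2,\dots$ be the cones. On a dense open subset of $\PP(Z_i)$, a definable set is given by a condition on Frobenius classes in a Galois cover \cite[Ch.\ 30]{FJ}. Expand this condition in irreducible characters; those which are geometrically reducible vanish on the Frobenius coset. By Lemma~\ref{L3.3},
\[
p^{(1-3n)/2}\,1_{\PP(C)}=\sum_Ka_Kt_K+o(1)\quad\text{in }\ell^2.
\]
Here the $a_K$ are nonzero constants, and the $K$ are geometrically distinct, each with support some $\PP(Z_i)$. There is a similar expansion for $C^*$.

The operator in (b) is an isometry modulo constants. By \eqref{3.1} it sends $1_{\PP(C)}$ to $-1_{\PP(C^*)}$. By (a), each $K^\vee$ therefore occurs in the expansion for $C^*$, so its support is one of the cones of $\cO^*$. If $K$ is supported on $Z_i$, that cone is $Z_i^\vee$, by (c) and equality of dimensions. The $Z_i^\vee$ are distinct. Taking only the terms supported on $Z_1$, we conclude that the Fourier transform of $1_{C\cap Z_1}$ is $-q^2+o(q^2)$ in quadratic mean on $C^*\cap Z_1^\vee\setminus\{0\}$, a set of size $\gg q^3$.

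However, up to $o(q^3)$ vectors, $C\cap Z_1$ is a union of $\beta q^2$ elements of $\cO$. The Fourier transform of such a union is $-\beta q^2+O(q)$ on $C^*\setminus\{0\}$. By Parseval's identity, the discrepancy contributes $o(q^2)$ in quadratic mean. Thus $\beta=1+o(1)$. So $Z=Z_1$ is the only cone, and almost all $X_u$ lie in $\cO$. Dually, almost all $T_u$ are tangent spaces of $\cO$. Since $X_u\subset T_u$, the lemma follows.
\end{proof}

Let $\F_0\subset\F$ be a countable elementary subfield over which the varieties under discussion are defined. {\em Generic} means generic over $\F_0$; for an $\E$-point it refers to the Weil restriction to $\F$. By the Lang--Weil estimate and saturation, an absolutely irreducible variety has rational points generic over any countable field of definition. We shall use the following principle, and its dual.
\begin{itemize}
\item[(P)] If $u_1,u_2\in U(\F((\tau)))$ are distinct and each is generic, then $T_{u_1}\cap X_{u_2}=0$. For three such points, $X_{u_1},X_{u_2},X_{u_3}$ are independent.
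\end{itemize}
Indeed, the locus of the tuple over $\F_0$ is absolutely irreducible and dominates each factor. By Lemma~\ref{L3.4}, it has a rational point consisting of distinct elements of $\cO$ with their tangent spaces. Failure of (P) is a closed condition, so it would persist at that point.

Fix a generic $u\in U(\F)$. Write $X=X_u$ and $T=T_u$, and let $M$ be the tangent space of $U$ at $u$. Differentiating local sections gives linear maps
\[
L_x:M\to T/X\quad(x\in X),\qquad R_\xi:M\to(T/X)^*\quad(\xi\in T^\perp).
\]
The form $\langle R_\xi a,L_xb\rangle=-\xi(\partial_a\partial_bx)$ is symmetric. It is nondegenerate for some rational pair $(x^0,\xi^0)$, since $\rho(Z)=2n$; denote that form by $(a,b)$. Put $A_x=L_{x^0}^{-1}L_x$ and $B_\xi=R_{\xi^0}^{-1}R_\xi$. By symmetry, $\cA=\{A_x\}$ and $\cB=\{B_\xi\}$ are spaces of self-adjoint operators containing $1$, and every $A_x$ commutes with every $B_\xi$.

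\begin{lem}\label{L3.5}
{\rm(i)} There are $O(q)$ pairs of nonzero rational vectors $(x,a)$ with $A_xa=0$, and likewise for $\cB$. In particular, $\dim\cA=\dim\cB=n$.

{\rm(ii)} The polynomials $\det A_x$ and $\det B_\xi$ are squares, and every nondegenerate rational form $(B_\xi a,A_xa)$ is elliptic.
\end{lem}

\begin{proof}
(i) Let $x\ne0$ have transcendence degree $e$ over $\F_0(u)$, and let $A_x$ have corank $j$. The locus of $(u,x)$ has dimension $2n+e$, and its projection to $V$ has rank $\le3n-j$. If $e+j>n$, the fiber through the generic point $(u,x)$ is smooth of positive dimension. It then contains a nonconstant $\F[[\tau]]$-point $(u',x)$, contrary to (P). So $O(p^{n-j})$ rational vectors $x$ have corank $j$.

(ii) Let $A_x$ be invertible. Slice $Z$ at $x$ by an affine subspace complementary to $X$. The resulting branch is the graph of a map $f:M\to V/T$, whose expansion begins with the quadratic forms $(B_\xi a,A_xa)$, up to a constant. Suppose that these have a rational common zero $a$ with $B_\xi a\ne0$ for all $\xi\ne0$. By Hensel's lemma, $f(\tau a')+f(-\tau a')=0$ for some $a'\equiv a\pmod\tau$. This gives three collinear points, contrary to (P).

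So by (i) there are $O(q/p)$ common zeros. Counted by Gauss sums, their number is $q+\sum_\xi\varepsilon_\xi+o(q)$. Here $\xi$ runs over the nondegenerate forms, and $\varepsilon_\xi$ is $1$ for a hyperbolic form and $-1$ for an elliptic one; the degenerate forms are negligible by (i). Hence almost all $\varepsilon_\xi$ are $-1$. Up to a fixed sign, $\varepsilon_\xi$ is the quadratic character of $\det A_x\det B_\xi$. The Lang--Weil estimate now gives (ii).
\end{proof}

\begin{lem}\label{L3.6}
There are an orthogonal decomposition $M=\E\oplus\E$ and $\sigma\in\operatorname{Gal}(\E/\F)$ such that $\cA=\{(t,t):t\in\E\}$ and $\cB=\{(\lambda,\lambda^\sigma):\lambda\in\E\}$.
\end{lem}

\begin{proof}
We may argue over $\F_p$. Let $\mathfrak A,\mathfrak B$ be the algebras generated by $\cA,\cB$. Note that if a subspace containing $1$ generates a field, then the norm is a squarefree polynomial on that subspace.

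$1^\circ$ We show that neither algebra has a nonzero submodule of dimension $<n$. Let $D$ be a simple $\mathfrak A$-submodule of dimension $k<n$. It accounts for $\gg q$ of the pairs in Lemma~\ref{L3.5}(i). A second copy of $D$ would produce at least $p+1$ copies, which is too many. So $\cB$ preserves $D$ and acts through the field $\operatorname{End}_{\mathfrak A}D$. By Lemma~\ref{L3.5}(i), the image of $\cB$ has dimension $k$. Thus $D$ is one-dimensional over this field, and $\cA$ also maps onto the field. By the same count, there are $A\in\cA$ and $B\in\cB$ with kernel exactly $D$.

Let $E$ be the generalized kernel of $A$. The nonzero quotients $\ker A^i/\ker A^{i-1}$, say $e$ in number, are isomorphic to $D$ as $\mathfrak B$-modules. So $B$ is nilpotent on $E$. By symmetry, $E$ is also the generalized kernel of $B$, and $M=E\oplus E^\perp$ is a decomposition for both algebras. On $\cB$, the determinant on $E$ is the $e$th power of a norm. Its linear factors vanish at $B$, whereas the determinant on $E^\perp$ does not. Hence $e$ is even, $A^{e/2}E$ is totally isotropic, and $E$ is hyperbolic. Both determinants on $E^\perp$ are squares.

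Repeating this, we reach a summand $M'$ of dimension $<2n$ which has no nonzero submodule of dimension $<n$ for either algebra. It is nonzero since $M$ is elliptic. Taking orthogonal complements, we see that $M'$ is simple for each algebra. So $\mathfrak B$ acts on it as a field, and the determinant is squarefree, a contradiction.

$2^\circ$ Suppose that $M$ is simple for $\mathfrak A\mathfrak B$. Then $\mathfrak A=\operatorname{Mat}_r(K_1)$, $\mathfrak B=\operatorname{Mat}_s(K_2)$ and $M=K^r\otimes_KK^s$, where $K=K_1K_2$ is a field. By $1^\circ$, $s[K:K_1]\le2$ and $r[K:K_2]\le2$. If $r=s=2$, the form on $M$ is the trace of a Hermitian form on $K^4$ or of a tensor product of two binary forms. In both cases it is hyperbolic, which is excluded.

So let $s=1$, say. The determinant is a square, so $K_2$ has degree $n$ rather than $2n$. If also $r=1$, then $K_1=K_2=\F_q$, which is impossible. Hence $M=\F_q^2$, and $\cA$ spans the self-adjoint operators over $\F_q$. The $\F_q$-determinant is then a quadratic form of rank $3$ on $\cA$. It is absolutely irreducible and takes the value $1$ at $1$, and its norm is a square. So its coefficients lie in a subfield of even index. That subfield contains the traces and determinants of the elements of $\cA$, and therefore the determinant of a nonzero commutator $[A,A']$. This skew-adjoint operator thus has nonzero eigenvalues in $\F_q$. Its eigenvectors are isotropic, and again $M$ is hyperbolic.

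$3^\circ$ So the two algebras have a common nontrivial submodule $D$. By $1^\circ$, $D$ and $D^\perp$ have dimension $n$ and are simple for each algebra. Since $M$ is elliptic, $M=D\oplus D^\perp$. On each summand both algebras act as $\F_q$, and $\cA,\cB$ map bijectively onto $\F_q$ by Lemma~\ref{L3.5}(i). The product of the two norms is a square, so the two maps $\cA\to\F_q$ differ by a field automorphism. The same holds for $\cB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
We first recall why $\cO_{\sigma,\nu}$ is an egg. The maps
\[
(t,x,y,w)\mapsto(t,\ x+at,\ y+bt^\sigma,\ w+2ax-2\nu by+a^2t-\nu b^2t^\sigma)
\]
fix $X_\infty$ and permute the $X_{a,b}$ transitively. On $X_{a,b}\setminus\{0\}$ we have $w=x^2/t-\nu y^2/t^\sigma$, which for $(x,y)\ne0$ is an injective additive function of $1/t$. So the other elements are pairwise disjoint modulo $X_{0,0}$. The tangent spaces at $X_{0,0}$ and $X_\infty$ are $w=0$ and $t=0$.

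For the converse, assume that there are counterexamples for infinitely many $p$, and apply the preceding lemmas to them.

$1^\circ$ We construct a surface. Over $\E$, Lemma~\ref{L3.6} gives bases $x_i$ of $X$ and $\xi_i$ of $T^\perp$, $i\in\Z/n\Z$, permuted cyclically by the Galois group. It also gives an orthogonal basis $\{\partial_e\}$ of $M$, whose members come in pairs attached to the $x_i$. The two members attached to $x_i$ are attached to $\xi_i$ and $\xi_{i+\kappa}$ respectively, for a fixed $\kappa$. Here $L_{x_i}\partial_e=0$ unless $e$ is attached to $x_i$, and the nonzero values $w_e$ form a basis of $T/X$. The same holds for $R$. As $u$ is generic, these frames extend to an \'etale neighborhood of $u$.

If $e$ is not attached to $x_i$, write $\partial_ex_i=\sum_lc_lx_l$. Given $l\ne i$, choose $f\ne e$ attached to $x_l$. The coefficient of $w_f$ in $\partial_f\partial_ex_i-\partial_e\partial_fx_i$ is $c_l$, while in $[\partial_f,\partial_e]x_i$ it is $0$. So the projective point $[x_i]$ is constant along $\partial_e$, and it sweeps out a surface $\Sigma_i$. Dually, $[\xi_j]$ is constant along the directions not attached to it.

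The surface $\Sigma=\Sigma_0$ is defined over $\E$. Sending a point to the span of its conjugates defines a dominant, generically finite map from the Weil restriction of $\Sigma$ to $U$. Also, $\xi_j$ vanishes on $\Sigma_i$ exactly when $j\notin\{i,i+\kappa\}$. So at most two of the $\Sigma_i$ equal $\Sigma$.

$2^\circ$ We show that $\Sigma$ is the image of $\PP^2$ under a rational map given by conics over $\E$. Let $\xi\in T^\perp$ be rational and generic over $\F_0(u)$. Let $H$ be the divisor cut out by $\xi$ on the minimal resolution $\widetilde\Sigma$ of $\Sigma$; it is connected. By Lemma~\ref{L3.5}(ii), the Hessian of $\xi$ on $\Sigma$ at $x_0$ is anisotropic over $\E$. So $H$ has a node at $x_0$ with conjugate branches. If they lay on the same component, that component would be defined over $\E$. An $\E$-point of it, generic over $\F_0(u,\xi)$, would give a generic $u'\ne u$ with $X_{u'}\subset\ker\xi$, contrary to (P). Hence they lie on distinct conjugate components $\Gamma,\Gamma'$.

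Let $y$ be a singular point of $H$ which is algebraic over $\F_0(\xi)$. Extend it to a local section over $Z^\vee$, and represent its image by a vector. From $\xi(y)=0$ and $\xi(dy)=0$ we get $d\xi(y)=0$, that is, $y\in X$. Since $y$ moves on a surface, $L_y$ has rank $\le2$. So $[y]=[x_i]$ for some $i$, and $\Sigma_i=\Sigma$ because $[x_i]$ is generic on $\Sigma_i$. Thus $H$ has at most two singular points, and they are nodes. If it had two, $\Sigma$ would be defined over the subfield of index $2$ in $\E$. Over that field $\Gamma$ would have four conjugates, too many for a connected curve with two nodes.

Therefore $H=\Gamma+\Gamma'$, with smooth components and $\Gamma\cdot\Gamma'=1$. Since $H\cdot(\Gamma-\Gamma')=0$ and $H^2>0$, the Hodge index theorem gives $\Gamma^2\in\{0,1\}$. If $\Gamma^2=0$, then $\Sigma$ is a quadric, and we invert the projection from $x_0$. If $\Gamma^2=1$, then $\Gamma$ is a conic. The system $|\Gamma|$ maps $\widetilde\Sigma$ birationally onto $\PP^2$, and $\Gamma'$ is numerically, hence linearly, equivalent to $\Gamma$. This map descends to $\E$ since $\widetilde\Sigma$ has an $\E$-point, and $H\sim2\Gamma$.

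$3^\circ$ Taking traces, we obtain a surjective $\F$-linear map $\pi:\Sym^2\E^3\to V$ such that $X_v=\pi(\E v^2)$ is a generic member of $U$ for generic $[v]\in\PP^2(\E)$. The map $[v]\mapsto X_v$ is generically finite, and $\dim_\F\ker\pi=2n$.

A tensor of rank $3$ can be written as $\sum_{i=1}^3t_iv_i^2$ using a generic self-polar triangle. Each vertex is generic, and none is algebraic over another. By (P), $\ker\pi$ contains no such tensor. Its $\E$-span is thus a linear system of singular conics. By Bertini's theorem, they have a common line or a common singular point. That is, $\ker\pi\subset v_0\E^3$ for some $v_0$, or $\ker\pi\subset\Sym^2W$ for some $2$-dimensional $W\subset\E^3$. In the first case the spaces $X_{v+zv_0}$, $z\in\E$, all lie in $X_v+\pi(v_0\E^3)$. This space has dimension $\le2n$, contrary to (P).

In the second case, choose coordinates with $W=\{(0,*,*)\}$. Then
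\[
V=\E^3\oplus\pi(\Sym^2W),\qquad X_{(1,a,b)}=\{(t,\ at,\ bt,\ \pi(t(a,b)^2)):t\in\E\}.
\]
The functionals on the last summand have the form $\Tr(tQ(a,b))$, where $Q$ runs through an $n$-dimensional $\F$-space of binary quadratic forms over $\E$. The family is homogeneous under translations of $(a,b)$, and the forms $\Tr(tQ)$ are those of Lemma~\ref{L3.5}(ii). By Lemma~\ref{L3.6}, after an $\E$-linear change of $(a,b)$, the forms $Q$ are $\lambda a^2-\nu\lambda^\sigma b^2$, $\lambda\in\E$. Here $\nu$ is a nonsquare because the trace forms are elliptic. The last coordinate is thus $a^2t-(\nu b^2t)^{\sigma^{-1}}$.

Apply $\sigma^{-1}$ to the third coordinate and rename $b,\nu,\sigma$. Then $U$ becomes the family of the $X_{a,b}$. By Lemmas~\ref{L3.4} and \ref{L3.2}(ii), $\cO=\cO_{\sigma,\nu}$ for a set of primes in the ultrafilter. This contradicts the choice of the eggs.
\end{proof}

\section{Translation Generalized Quadrangles}

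An egg $\cO$ in $V$ defines a generalized quadrangle $T(\cO)$ of order $(q,q^2)$. Its points are the vectors of $V$, the cosets of the tangent spaces, and a symbol $\infty$. Its lines are the cosets of the elements of $\cO$, together with one symbol for each element. Every translation generalized quadrangle of order $(q,q^2)$ arises in this way \cite[8.7.1]{PT}. The elementary egg gives the classical quadrangle $Q(5,q)$, and the other eggs $\cO_{\sigma,\nu}$ give the point-line duals of the Kantor--Knuth flock quadrangles \cite{Kan,Pay}. In this language, Theorem~\ref{T1.1} reads as follows.

\begin{thm}\label{T4.1}
Let $q=p^n$, where $p>p_0(n)$ is prime. A translation generalized quadrangle of order $(q,q^2)$ is isomorphic to $Q(5,q)$ or to the point-line dual of a Kantor--Knuth flock quadrangle.
\end{thm}

\end{document}
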